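# Stabilized ellipsoid embeddings and the Jankins–Neumann ziggurat

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute, in every dimension, the smallest ball into which a given ellipsoid embeds symplectically once sufficiently many axes of a fixed size are added to the domain and equally many planes are added to the target. The answer is an explicit fractal: the Jankins–Neumann ziggurat from circle dynamics, corrected along a Fibonacci staircase and a Pell staircase. The obstructions hold for any number of stabilizations. They come from a positivity theorem for counts of rational curves in $\mathbb{CP}^n$ with multidirectional tangency constraints. The embeddings are obtained by duality with closed positive currents.

## 1. Introduction

### 1.1. Motivation

Put $E(a)=\{\sum\pi|z_i|^2/a_i\le1\}\subset\mathbb C^n$ and $B^{2n}(\mu)=E(\mu,\dots,\mu)$. For which $\mu$ is there a symplectic embedding $E(a)\hookrightarrow B^{2n}(\mu)$? McDuff–Schlenk [MSch] answered this for $n=2$ and found an infinite Fibonacci staircase. Guth [Gu] discovered that multiplying both sides by $\mathbb C^N$ allows many new embeddings. Following work of Hind–Kerman [HK], Hind [H] and others, McDuff–Siegel [MS4] solved this stabilized problem for $n=2$.

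The obstructions in the stabilized problem come from rational curves with a constraint at one point. Such counts were developed for a single local divisor in [CM, MS1], and for several in [MS2]. Mikhalkin–Siegel [MiS] gave a recursion for their virtual versions, but it has signs and does not show when a count is nonzero. The nonvanishing arguments in [MS1, MS2, MS4] are four-dimensional.

For $n\ge3$ much less is known. Buse–Hind [BH] treated very thin and certain nearly round ellipsoids. Faisal [F] proved the stable bound $\mu\ge(n+1)/\sum a_i^{-1}$ for sufficiently thin ones. The related ball packing problem was solved in [O]. In this paper we find the stable obstructions for all ellipsoids in all dimensions, and prove that they are sharp in the limit of many stabilizations.

### 1.2. Main results

Fix $n\ge2$. For $a\in\mathbb R^n_{>0}$ and $b>0$ put
$$c_N(a,b)=\inf\{\mu : E(a_1,\dots,a_n,\underbrace{b,\dots,b}_N)\hookrightarrow B^{2n}(\mu)\times\mathbb C^N\}.$$
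This is nonincreasing in $N$.

For $\kappa=1,2$ define $f_0=1$ and $f_{j+1}=1/(\kappa(4-\kappa-f_j))$. These are the Fibonacci and Pell ratios
$$1,\tfrac12,\tfrac25,\tfrac5{13},\ldots\searrow f_\infty=\tfrac{3-\sqrt5}2,\qquad 1,\tfrac12,\tfrac13,\tfrac3{10},\tfrac5{17},\ldots\searrow f_\infty=1-\tfrac1{\sqrt2}.$$
Put $\mathcal F_\kappa=(0,f_\infty)\cup\{f_1,f_2,\dots\}$.

**Definition 1.2.1.** The set $\mathcal Z_n$ consists of the following *classes* $(d;m)\in\mathbb Z_{\ge1}\times\mathbb Z^n_{\ge1}$, together with those obtained by permuting the $m_i$.

- $d=1$ and $\sum(m_i-1)=n-1$.
- $d\ge2$ and
$$m=dk+(d-q,\,q,\,1,\dots,1).\tag{1.1}$$
Here $0<q<d$ is prime to $d$, and $k\in\mathbb Z^n_{\ge0}$ satisfies $\sum k_i=n$, $k_1\ge k_2$, $k_3\ge\dots\ge k_n$ and $k\ne(1,\dots,1)$. If $k=(2,0,1,\dots,1)$ we require $q/d\in\mathcal F_1$. If $k=(1,0,2,1,\dots,1)$ we require $q/d\in\mathcal F_2$.

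Every class satisfies $\sum(m_i-1)=(n+1)d-2$.

**Theorem 1.2.2.** *For all $n\ge2$, $a$ and $b$,*
$$\lim_{N\to\infty}c_N(a,b)=Z(a,b):=\max_{(d;m)\in\mathcal Z_n}\frac{\min(m_1a_1,\dots,m_na_n,\,b)}d.$$
*In particular, for any $N\ge0$, an embedding $E(a)\times\mathbb C^N\hookrightarrow B^{2n}(\mu)\times\mathbb C^N$ forces $\mu\ge\sup_bZ(a,b)$.*

Say that $E(a)$ *fits stably in the unit ball* if $\lim_Nc_N(a,b)\le1$ for every $b$. Proposition 2.1.2 turns the theorem into the following test.

**Corollary 1.2.3.** *If*
$$\sum_{i=1}^n\lfloor d/a_i\rfloor\ge(n+1)d-1\quad\text{for all }d\ge1,$$
*then $E(a)$ fits stably in the unit ball. The converse holds whenever at least two of the $a_i$ exceed $1$.*

The same inequalities govern rotation numbers of products of circle homeomorphisms, by work of Jankins–Neumann [JN] and Naimi [N]. Calegari–Walker [CW] named the resulting region a ziggurat.

**Example 1.2.4.** The ellipsoid $E(\frac25,\frac34,5)$ has $\frac32$ times the volume of $B^6(1)$. It fits stably, since $\lfloor d/2\rfloor+\lfloor d/3\rfloor+\lfloor d/5\rfloor\ge d-1$. None of its axes can be lengthened, because of the classes $(2;5,3,1)$, $(3;8,4,1)$ and $(5;13,7,1)$ respectively. ◊

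The lower bound rests on an enumerative result. Let $\mathcal N(d;m)$ count rational curves of degree $d$ in $\mathbb{CP}^n$ along which the $i$th coordinate of a fixed local chart vanishes to order $m_i$ at a marked point (see §4.1).

**Theorem 1.2.5.** *We have $\mathcal N(d;m)>0$ for every $(d;m)\in\mathcal Z_n$.*

The case $m=((n+1)d-1,1,\dots,1)$ says that the local tangency invariants of $\mathbb{CP}^n$ defined in [MS1] are positive in all degrees and dimensions.

**Remark 1.2.6.** For $n=2$, $\sup_bZ(a,b)$ is the function of [MS4], where it is attained with $N=1$ and $b=\infty$. We do not prove this stronger form for $n\ge3$. Our $N$ depends on $a$, $b$ and the permitted error, and is not effective. ◊

We treat the combinatorics in §2. In §3 we twist the complex structure of $\mathbb{CP}^n\times\mathbb C^N$ and show that any current obstructing an embedding for all twists must yield a rational curve. In §4 we prove Theorem 1.2.5. The main idea there is to project a torus chart onto $(\mathbb C^*)^2$ by a generic monomial map, which makes four-dimensional automatic transversality available in every dimension. We then produce one curve by Hermite–Padé approximation.

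## 2. The ziggurat

In this section we show that, with a short list of exceptions, every obstruction allowed by the index formula is implied by one from $\mathcal Z_n$. We use the coordinates $w_i=1/a_i$, and say that $(d;m)$ *covers* $w$ if $dw_i<m_i$ for all $i$.

### 2.1. Maximal classes

The following is the familiar comparison of two descriptions of the ziggurat (compare [JN, CW, Go]). We include a proof because we need the bound on denominators.

**Lemma 2.1.1.** *Let $r_1\ge r_2\ge r_3\ge1$ be integers with sum at most $d+1$. Then $[r_1/d,\,1-r_2/d]$ contains a fraction with denominator at most $d/r_3$.*

*Proof.* Otherwise the interval lies strictly between consecutive Farey fractions $p/e<p'/e'$ of order $\lfloor d/r_3\rfloor$, and $r_3(e+e')>d$. Its length is at least $(r_3-1)/d$, and its distances from the two fractions are at least $1/de$ and $1/de'$. Hence $d\ge(r_3-1)ee'+e+e'$. If $e,e'\ge2$, this is at least $r_3(e+e')$, a contradiction. If $e=1$, the first distance is $r_1/d$, so $d\ge(2r_3-1)e'+1\ge r_3(e'+1)$, again a contradiction. The case $e'=1$ is symmetric. ∎

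Consecutive terms $f_j,f_{j+1}$ are Farey neighbors. Indeed this holds for $j=0,1$, and the two-step recursions $f\mapsto\frac{3-f}{8-3f}$ and $f\mapsto\frac{2-f}{7-4f}$ lie in $SL_2(\mathbb Z)$.

**Proposition 2.1.2.** *Suppose no class in $\mathcal Z_n$ of degree at most $D$ covers $w$. Then one of the following holds.*

(a) $\sum\lfloor dw_i\rfloor\ge(n+1)d-1$ *for all $d\le D$.*

(b) *After a permutation, $w$ is coordinatewise at least $(1,\dots,1)$, or at least $(4-\kappa-f_j,\ f_{j+1},\ \kappa,1,\dots,1)$ for some $\kappa,j$. When $n=2$ we take $\kappa=1$ and keep only two entries.*

*Proof.* Suppose (a) fails at $d$, and put $k_i=\lfloor w_i\rfloor$. Then $\sum k_i\le n$. Equality holds, since otherwise a class of degree one covers $w$. The integers $r_i=\lfloor dw_i\rfloor-dk_i+1$ satisfy $\sum(r_i-1)\le d-2$. Apply Lemma 2.1.1 to the three largest, with $r_3=1$ if $n=2$. After decreasing $d$ and permuting, we obtain a pair $(d;m)$ of the form (1.1) which covers $w$.

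This pair is not in $\mathcal Z_n$. So either $k=(1,\dots,1)$, or $k$ is one of the two special vectors and $f_{j+1}<q/d<f_j$ for some $j$. In the latter case $f_j$ and $f_{j+1}$ have denominators less than $d$. If $w_2<f_{j+1}$, the class with the same $k$ and ratio $f_{j+1}$ covers $w$. If $w_1<4-\kappa-f_j$, then $j\ge1$ and the class with ratio $f_j$ covers $w$. Both are excluded, so (b) holds. ∎

### 2.2. The Fibonacci and Pell corners

**Lemma 2.2.1.** *In case (b) there is a holomorphic chart $y$ centered at a point of $\mathbb{CP}^n$ in which no irreducible curve, of any degree $d$, has a branch with $\operatorname{ord}y_i>dw_i$ for all $i$.*

*Proof.* For $(1,\dots,1)$ use linear coordinates. Otherwise put $\iota=4-\kappa$. Let $y_3,\dots,y_n$ be equations of degrees $\kappa,1,\dots,1$ for a smooth surface $W$. Choose $y_1,y_2$ so that $y_1y_2=0$ defines an irreducible anticanonical curve in $W$ near its node.

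A curve $C$ as in the statement lies in $W$ by Bézout's theorem. It is not the nodal curve, whose branches are smooth and whose degree $\iota\kappa$ exceeds $1/f_\infty$. So its orders $p,q$ in $y_1,y_2$ satisfy $p+q\le\iota d$ and $pq>d^2/\kappa$. Adjunction and the Hodge index theorem give
$$(p-1)(q-1)\le d^2/\kappa-\iota d+2.$$
Hence $p+q=\iota d$, and the indefinite integral form $G(d,q)=\kappa q(\iota d-q)-d^2$ has value at most $\kappa$.

Also $f_{j+1}<q/d<f_j$. So $(d,q)$ is a combination, with positive integer coefficients, of two integral vectors in the same component of $\{G>0\}$. Since $\sqrt G$ is superadditive there, $G(d,q)\ge4$. This is a contradiction. ∎

## 3. Currents and embeddings

In this section we prove the upper bound in Theorem 1.2.2. In §3.1 we reduce it to a statement about currents. In §3.2 and §3.3 we show that an extremal obstructing current lies over an algebraic curve, and in §3.4 we bound the index of that curve.

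### 3.1. Positive currents

A *positive current* on a closed almost complex manifold $(Y,J)$ will mean a positive linear functional $\phi\mapsto\int\phi\,dT$ on continuous functions $TY\to\mathbb R$ satisfying $\phi(cv)=|c|^2\phi(v)$ for $c\in\mathbb C$. It is thus a measure on complex tangent lines. It acts on a two-form $\alpha$ through $\alpha(v,Jv)$, and is *closed* if it kills exact forms.

For a complex function $g$, norms of differentials are taken along the line in question. They are normalized so that $|dg|^2=|\partial g|^2+|\bar\partial g|^2$ and $g^*dA=|\partial g|^2-|\bar\partial g|^2$. We first record a version of the Skoda–El Mir theorem.

**Lemma 3.1.1.** *Let $g$ be smooth on an open set $U$, with $|\bar\partial g|\le C|g|$. If $T$ is closed on $\{g\ne0\}$, then $1_{g\ne0}T$ is closed on $U$.*

*Proof.* The claim is local, so assume $\log g=u+iv$ with $u<-1$. Then $du\wedge dv\ge|d\log g|^2-C$. Let $F(u)$ equal $0$ for $u\le-2k$, equal $-1/u$ for $u\ge-k$, and be linear in between. Thus $F^2\le F'\le1$.

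For a cutoff $\varphi$, apply $T$ to $d(\varphi^2F(u)\,dv)$, after smoothing $F$. Cauchy–Schwarz bounds $\int\varphi^2F'|d\log g|^2dT$ independently of $k$. So $du/u$ is locally square integrable on $\{g\neq 0\}$. The cutoffs $\chi(u/k)$ therefore converge to $1_{g\ne0}$ with differentials tending to zero in $L^2$. ∎

Suppose $J$ has a holomorphic chart $y$ centered at $p$, and normalize $dd^c\log|z|^2=\delta_0$. For a weight vector $a$, let $\nu_a(T)$ be the Lelong number at $p$ of a closed positive current with respect to $\max a_i\log|y_i|^2$. We use the following facts from [D, Ch. III].

- $\nu_a$ is linear and upper semicontinuous, and is unchanged by bounded changes of the plurisubharmonic weight.
- For a curve, $\nu_a$ is the sum of $\min_i a_i\operatorname{ord}y_i$ over the branches at $p$.
- $\nu_a$ is at most $\max a_i$ times the ordinary Lelong number.
- $\nu_a$ does not decrease under a proper projection which forgets some coordinates.

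The next lemma combines Sullivan's duality [Su] with the blowdown argument of McDuff–Polterovich [MP].

**Lemma 3.1.2.** *Let a symplectic form $\Omega$ tame $J$, and let $a$ be rational. Let $D\not\ni p$ be a closed set which is locally the zero set of a function as in Lemma 3.1.1. If $\nu_a(T)<T(\Omega)$ for every closed positive $T\ne0$, then $E(\lambda a)$ embeds in $(Y\setminus D,\Omega)$ for all $\lambda<1$.*

*Proof.* Choose an integer $K$ with $Ka$ integral. For multi-indices put $|\beta|_a=\sum\beta_i/a_i$, and set
$$\psi_\varepsilon=\frac1K\log\sum_{|\beta|_a\le K}\varepsilon^{2(K-|\beta|_a)}|y^\beta|^2.$$
Let $\chi$ be a cutoff near $p$, and let $\chi_r$ be smaller cutoffs decreasing to $1_p$. The form $\gamma_r=dd^c(\chi\psi_0)-\chi_r\,dd^c\psi_0$ is smooth. For closed positive $T$, the number $-T(\gamma_r)$ decreases to $\nu_a(T)$. By compactness, $\Omega+\gamma_r$ is positive on all nonzero such $T$ for some $r$.

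By Lemma 3.1.1 it is also positive on nonzero positive currents which are only closed off $D$, since we may assume $\gamma_r=0$ near $D$. The Hahn–Banach theorem then gives a one-form $\eta$, compactly supported in $Y\setminus D$, such that $\Omega+\gamma_r+d\eta$ tames $J$.

For small $\varepsilon$, the closed form $\Omega_\varepsilon=\Omega+d\eta+dd^c(\chi\psi_\varepsilon)$ therefore tames $J$. By Moser's argument it is isotopic to $\Omega$ with support in $Y\setminus D$. In the coordinates $\varepsilon^{-1/a_i}y_i$ it converges smoothly on compact sets to $dd^c\psi_1$. This is a toric Kähler form whose moment image is that of the open ellipsoid. A second application of Moser's argument finishes the proof. ∎

### 3.2. Twisted stabilizations

Let $x$ be affine coordinates on $\mathbb C^n\subset\mathbb{CP}^n$, and let $\omega$ be the Fubini–Study form with lines of area one. Let $\Theta$ be the set of smooth $(0,1)$-forms with compact support in $\mathbb C^n\setminus0$. For finite $I\subset\Theta$ put
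$$Y_I=\mathbb{CP}^n\times(\mathbb{CP}^1)^I,$$
with fiber coordinates $s_\theta$. Give $Y_I$ the almost complex structure for which the projection to $\mathbb{CP}^n$ is holomorphic and $\bar\partial s_\theta=\theta$. It is smooth, since $\bar\partial(1/s_\theta)=-\theta/s_\theta^2$, and it is standard near the origin.

A rational curve $u$ with $u(0)=0$ has a unique holomorphic *lift* to $\mathbb{CP}^n\times\mathbb C^I$ sending $0$ to the origin.

**Proposition 3.2.1.** *Let $a,b$ be rational, and suppose $\lim_Nc_N(a,b)>1$. Choose any finite $I_0\subset\Theta$ and any holomorphic chart of the form $(y_1,\dots,y_n,s)$ at the origin of $Y_{I_0}$. Then there is a simple rational curve $u$ of degree $d\le b$, with $u(0)=0$, whose lift has $\operatorname{ord}_0y_i\ge d/a_i$ for all $i$.*

We begin the proof by choosing a current. Put $\sigma_R=dd^c\log(R^2+|s|^2)$. On complex lines we have $s_\theta^*\sigma_R\ge-CR^{-2}\omega$. So every closed positive current has nonnegative *fiber degrees* $T(s_\theta^*\sigma_R)$. Moreover, for any $A>0$ the form $\Omega=\omega+A\sum s_\theta^*\sigma_R$ tames $J$ when $R$ is large.

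For $I\supset I_0$, let $\nu_I$ be the Lelong number with weights $(a,b,\dots,b)$. Apply Lemma 3.1.2 with $D$ the union of the divisors at infinity. We get a closed positive $T$ with $\nu_I(T)\ge T(\Omega)=1$. Letting $A\to\infty$ and rescaling gives one with zero fiber degrees and $\nu_I(T)\ge T(\omega)=1$.

Let $\mathcal K$ be the set of families $T=(T_I)$ of closed positive currents which are compatible under pushforward and have zero fiber degrees and $T(\omega)=1$. It is compact and convex. The function $\nu=\inf_{I\supset I_0}\nu_I$ is a decreasing limit, so it is affine and upper semicontinuous. By compactness its maximum is at least one. By Bauer's principle we may **fix an extreme point $T\in\mathcal K$ with $\nu(T)\ge1$**. Extremality has two consequences.

**(E1)** An algebraic subset of $\mathbb{CP}^n$, or a divisor $\{s_\theta=\infty\}$, carries either all of $T$ or none of it. This follows from Lemma 3.1.1. If the set misses the origin, it carries none.

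**(E2)** If $F_j:Y_{I_j}\to[0,1]$ are smooth and $\int|dF_j|^2dT\to0$, then a subsequence of $F_jT$ converges to a multiple of $T$. Indeed, every cluster point is closed and lies between $0$ and $T$.

Finally, let $g$ be $s_\theta$ plus a smooth function on $\mathbb{CP}^n$. Vanishing of the fiber degree gives $T(g^*\alpha)=0$ for every two-form $\alpha$ on $\mathbb{CP}^1$. Hence
$$\int|\partial g|^2dT=\int|\bar\partial g|^2dT.\tag{3.1}$$

### 3.3. Slices of the extremal current

Normalize tangent vectors that are not vertical to have unit length in $\mathbb{CP}^n$. By Fubini's theorem, $|dz|^{-1}$ is locally $T_\emptyset$-integrable on $\mathbb C^n$ for almost every linear function $z$. Fix such a $z$.

For $\phi\in C^\infty_c(\mathbb C^n)$, closedness shows that the gradient of $z_*(\phi|dz|^2T)$ has mass at most $C\int|d\phi|\,dT$. So this measure has a density $M_\phi$, and the Sobolev inequality gives
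$$\|M_\phi\|_{L^2}\le C\int|d\phi|\,dT.\tag{3.2}$$
Likewise, each bounded Borel set $U$ has a density $M_U(c)$. It is the mass in $U$ of the slice of $T$ at $z=c$.

**Lemma 3.3.1.** *There is $M_0>0$ with the following property. If $U\subset\mathbb C^n$ is an open ball whose closure misses $\{|x|\le1\}$, then $M_U\in\{0\}\cup[M_0,\infty)$ almost everywhere.*

The idea is that a suitable $s_\theta$ approximates a meromorphic function with poles only along the slice in $U$. It also vanishes at the origin, so its degree cannot be small.

*Proof.* Take a smooth $h\ge0$ with $\{h>0\}=U$, so that $|dh|^2\le Ch$. Take a cutoff $\varphi$ which equals $1$ near $\overline U$ and vanishes on $\{|x|\le1\}$. Almost every $c\ne0$ with $M:=M_U(c)>0$ has these properties, where $\zeta=z-c$:

- $c$ is a Lebesgue point of $M_U$, of $M_{h^2}$, and of each $M_{\{0<h<1/j\}}$;
- $M_{h^2}(c)>0$, and $M_{\{0<h<1/j\}}(c)\to0$;
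- for all $r$,
$$\int_{\operatorname{supp}\varphi\,\cap\{|\zeta|\le r\}}|dz|^{-1}dT\le Cr^2.\tag{3.3}$$

By (E1), $T$ does not charge $\{\zeta=0\}$. Let $\beta$ be a cutoff on the unit disk, equal to $1$ on the disk of radius $\frac12$, and put $\beta_\delta=\beta(\zeta/\delta)$. For small $\delta$ put $L=\log(1/\delta)$ and
$$\theta=h\,\bar\partial\frac{1-\beta_\delta}\zeta,\qquad g_0=s_\theta-h\,\frac{1-\beta_\delta}\zeta.$$
By (3.1) and (3.3), $\int|dg_0|^2dT\le CL$. For a large number $K=K(\delta)$ put
$$g=g_0\,\beta(g_0/K),\qquad f=g+h/\zeta.$$
Then $|g|\le K$ and $|dg|\le C|dg_0|$. Where $|g_0|<K/2$ we have $\bar\partial f=\beta_\delta\bar\partial h/\zeta$.

**Step 1:** *$f$ almost preserves orientation.* Let $\mathcal B$ be the set of lines on which $|\partial f|<2|\bar\partial f|$. On $\mathcal B$ we have $|df|\le C(|dg_0|+|dh|/|\zeta|)$. Differentiating $h/\zeta$ then gives $h|dz|\le C(|\zeta|^2|dg_0|+|\zeta|)$. Since $|dh|^2\le Ch^{1/2}$, on $\mathcal B$ we get
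$$|dh|^2/|\zeta|^2\le G:=C\,1_U\,|dz|^{-1/2}\big(|\zeta|^{-3/2}+|\zeta|^{-1}|dg_0|^{1/2}\big).$$
By (3.3) and Hölder's inequality with exponents $4/3$ and $4$, the function $G$ is integrable and $\int_{|\zeta|\le\delta}G\,dT\le C\delta^{1/2}L^{1/4}$.

On $\mathcal B\cap\{|g_0|<K/2\}$ we have $|\zeta|\le\delta$ and $|df|^2\le CG$. On the rest of $\mathcal B$ we have $|df|^2\le C(G+|dg_0|^2)$, and this contribution tends to zero as $K\to\infty$. So for small $\delta$ we may choose $K$ with
$$\int_{\mathcal B}|df|^2dT\le\delta^{1/3}.$$

**Step 2:** *$f$ has degree $O(M)$.* Let $\alpha\ge0$ be a compactly supported radial two-form on $\mathbb C$ of mass one. Write $\alpha=d\xi$, with $\xi$ bounded and $|\xi(w)|\le1/|w|$. Closedness gives
$$T\big((1-\varphi\beta_\varepsilon)f^*\alpha\big)=T\big(d(\varphi\beta_\varepsilon)\wedge f^*\xi\big).$$
Let $\varepsilon\to0$ with $\delta$ fixed. Since $g$ is bounded, $|\xi(f)|\le C'\min(1,|\zeta|/h)$, where $C'$ depends on $K$ and $\alpha$. We estimate the three terms of $df$ using (3.3).

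- The term $dg$ contributes $o(1)$, by Cauchy–Schwarz.
- The term $dh/\zeta$ contributes $O(\varepsilon^{1/2})$, since $|\xi(f)||dh|\le C'|\zeta|^{1/2}$.
- The term $h\,dz/\zeta^2$ contributes $o(1)$ on $\{h<2K\varepsilon\}$, by the choice of $c$. Elsewhere $|\xi(f)|\le2|\zeta|/h$, and it contributes at most $C_0M+o(1)$, with $C_0$ absolute.

By Step 1 and Fatou's lemma, $T(f^*\alpha)\le C_0M$. Off $\mathcal B$ we have $|df|^2\le2f^*dA$. So for small $\delta$,
$$\int_{|f|\le r}|df|^2dT\le C_1Mr^2\qquad\text{for }r\ge\delta^{1/7},\tag{3.4}$$
with $C_1$ absolute.

**Step 3:** *$f$ is rarely small.* Let $F$ be a cutoff of $\log|f|/L$, equal to $1$ for $|f|\le\delta^{1/8}$ and to $0$ for $|f|\ge1$. Summing (3.4) over dyadic annuli gives $\int|dF|^2dT\le C/L$. Make $F$ smooth by a logarithmic cutoff in a tiny tube around $\{\zeta=0\}\cap\operatorname{supp}\varphi$. By (3.3) this can be done preserving the estimate. By (E2), $FT\to\lambda T$ along a sequence $\delta\to0$. We claim that $\lambda=0$.

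Let $\alpha_r$ be rescalings of a radial bump form of mass one, supported in $r\le|\zeta|\le2r$. Put $V(r)=T(Fh^2\zeta^*\alpha_r)$. On the support of $F$ we have $|f|\le1$, and
$$h|dz|\le|\zeta|^2(|df|+|dg|)+|\zeta||dh|.$$
Hence $V(r)\le Cr^2L$, so $V(1/L)\to0$.

For fixed $r$, the form $\alpha_r-\alpha_{1/L}$ has a primitive of size $O(1/|\zeta|)$ supported in $1/L\le|\zeta|\le2r$. Closedness and (3.3) give
$$|V(r)-V(1/L)|\le C\sqrt{\log L/L}+Cr.$$
Let $\delta\to0$ and then $r\to0$. We get $\lambda M_{h^2}(c)=0$, which proves the claim.

**Step 4:** *Conclusion.* Put $r=\delta^{1/7}$. On $\{|x|<1,\ |s_\theta|<r\}$ the complex structure is standard, $f=s_\theta$ and $F=1$. The ordinary Lelong number of $T_{\{\theta\}}$ at the origin is at least $1/\max(a_i,b)$. Monotonicity in the coordinates $(x,s_\theta/r)$ gives a constant $c_0=c_0(a,b)>0$ with
$$c_0\le\int_{|x|<1,\,|s_\theta|<r}\big(|dx|^2+r^{-2}|ds_\theta|^2\big)dT\le o(1)+C_1M.$$
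Take $M_0=c_0/C_1$. ∎

*Proof of Proposition 3.2.1.* Fix $x\in\mathbb C^n$ with $|x|>1$. Let $\rho(r)$ be $r^{-2}$ times the mass of $T_\emptyset$ in the ball of radius $r$ about $x$. Lemma 3.3.1 gives $M_0M_U\le M_U^2$. Apply this to the ball of radius $r/2$, use (3.2), and sum over $n$ independent choices of $z$. For small $r$ we obtain
$$\rho(r/2)\le C\rho(r)^2.$$
So where the Lelong number vanishes, the mass decays faster than every power of $r$. Such points form a $T_\emptyset$-null set.

Now $T_\emptyset$ has mass in $\mathbb C^n\cap\{|x|>1\}$, since $\omega$ is exact on $\mathbb C^n$. By Siu's theorem [Si], the set where the Lelong number is at least $\varepsilon$ is algebraic of dimension at most one. So $T_\emptyset$ charges an irreducible curve $C$. By (E1) it acts on forms as $[C]/d$, where $d=\deg C$.

Let $u:\Sigma\to C$ be the normalization. By (E1), $T$ charges no fiber. Lift $T_I$ over the regular part of $C$ and extend by Lemma 3.1.1. This gives a closed positive current $\widehat T$ on $\Sigma\times(\mathbb{CP}^1)^I$ with zero fiber degrees.

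Let $\eta$ be a holomorphic one-form on $\Sigma$. Since $ds_\theta\in L^2$, truncating $s_\theta$ gives
$$0=\widehat T(ds_\theta\wedge\eta)=\frac1d\int_\Sigma u^*\theta\wedge\eta.$$
As $\theta$ is arbitrary, $\eta=0$. Thus $\Sigma=\mathbb{CP}^1$.

Solve $\bar\partial\varphi_\theta=u^*\theta$. The argument for (3.1) shows that $d(s_\theta-\varphi_\theta)=0$ on $\widehat T$-almost every line. Hence $\widehat T$ is an integral, of total weight $1/d$, of the graphs of $\varphi+v$ with $v\in\mathbb C^I$. The image of one of these graphs has $\nu_I\ge d$.

By the Cauchy–Pompeiu formula we may choose $I$ so large that $\varphi$ separates the points of $u^{-1}(0)$ and has nonzero derivative at each. The graph then meets the origin only once, and its Lelong number is $\min(a_i\operatorname{ord}y_i,\ b)$. This proves the proposition. ∎

### 3.4. The upper bound

**Lemma 3.4.1.** *Given $b$, one can choose $I_0$ and the chart so that the following holds. If a simple rational curve of degree $d\le b$ has a lift with $\operatorname{ord}_0y_i\ge m_i\ge1$, then $\sum(m_i-1)\le(n+1)d-2$.*

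*Proof.* Simple maps of degree $d$ with $u(0)=0$ form a manifold of complex dimension $(n+1)d$. For each such $u$, the derivative $s_\theta'(0)$ of the lift is a nonzero linear functional of $\theta$, even among forms supported in $1\le|x|\le2$. By Sard–Smale, a generic $I_0$ with more than $(n+1)b$ elements has $s'(0)\ne0$ for every $u$.

Put $y_i=x_i-P_i(s)$, with $P_i$ polynomials of large fixed degree and no constant term. As $s'(0)\ne0$, varying $P_i$ varies the jet of $y_i$ arbitrarily. So for generic $P_i$ the conditions are transverse for all $m_i\le(n+1)d$, which suffices. A nonempty solution set has real dimension at least four, because the reparametrizations fixing $0$ act freely on it. ∎

*Proof that $\lim_Nc_N\le Z$.* By scaling, suppose that $Z(a,b)<1<\lim_Nc_N(a,b)$. Enlarging $a$ and $b$ slightly, assume they are rational. Choose $\lambda>1$ with $\lambda Z(a,b)<1$, and put $w_i=1/(\lambda a_i)$. No class in $\mathcal Z_n$ of degree at most $b$ covers $w$.

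For any chart, Proposition 3.2.1 gives a curve of degree $d\le b$ with $\operatorname{ord}y_i>dw_i$. In case (a) of Proposition 2.1.2 this contradicts Lemma 3.4.1. In case (b), with $I_0=\emptyset$, it contradicts Lemma 2.2.1. ∎

## 4. Curves with multidirectional tangency constraints

In §4.1 we define $\mathcal N(d;m)$ and deduce the lower bound from Theorem 1.2.5. We prove that theorem for curves in a plane, a quadric or a cubic surface in §4.2, and in the remaining cases in §4.3 and §4.4.

### 4.1. The count and its obstruction

Fix $(d;m)\in\mathcal Z_n$. Let $Y$ be the product of $\mathbb{CP}^n$ with $N\ge0$ two-tori, and extend $m$ by ones. A *structure* is an almost complex structure tamed by some Kähler form on $Y$, together with a holomorphic chart $y$ at a point $p$. Any two structures are joined by a path.

Call a simple marked sphere of degree $d'\le d$ *dominating* if $\operatorname{ord}y_i\ge m_id'/d$ for all $i$. Let $\mathcal M$ be the space of dominating spheres of degree $d$. Call a structure *good* if there are none of smaller degree.

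Simple spheres of degree $d'$ with orders at least $m'$ have index $2\big((n+1)d'-2-\sum(m'_i-1)\big)$, and they are generically regular [CM, MS2]. For $0<d'<d$, equation (1.1) gives
$$\sum\big(\lceil m_id'/d\rceil-1\big)=(n+1)d'-1.$$
Hence generic structures are good, and so are all members of a generic path.

Suppose spheres converge to a nodal curve. Consider the branch at the marked point or, if that point lies on a tree of ghosts, the nonconstant branches attached to the tree. Semicontinuity of $\nu_{(1/m_i)}$, applied to the nearby portions of the curves, gives
$$\sum_{\text{branches}}\min_i\frac{\operatorname{ord}y_i}{m_i}\ \ge\ \limsup\,\min_i\frac{\operatorname{ord}y_i}{m_i}.\tag{4.1}$$
This is the "hidden constraint" of [MS2]. So in a limit of dominating spheres, some component covers a dominating sphere.

It follows that $\mathcal M$ is compact for good structures and along paths of them. Its signed count $\mathcal N(d;m)$ is therefore independent of the structure. It is also independent of $N$, as one sees from product structures. If $\mathcal M$ is finite but not regular, its points count with their local degrees.

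For $d=1$, use the standard structure. The lines through $p$ form $\mathbb{CP}^{n-1}$. The constraints are a section of a bundle with graded pieces $\mathcal O(j)$, $1\le j<m_i$. Thus $\mathcal N(1;m)=\prod(m_i-1)!>0$.

*Proof that $c_N\ge Z$, assuming Theorem 1.2.5.* An embedding into $B^{2n}(\mu)\times\mathbb C^N$ gives one into $Y$, with large tori and lines of area slightly more than $\mu$. Write $a$ for the full list of axes. Choose a good structure which is standard on a neighborhood of the ellipsoid. There is then a curve in $\mathcal M$.

On that neighborhood consider
$$\Psi(z)=\sup\Big\{\sum t_i\big(1+\log(\pi|z_i|^2/t_i)\big):\ t_i\ge0,\ \sum t_i/a_i\ge1\Big\}.$$
This function is plurisubharmonic. It equals $\pi|z|^2$ outside the ellipsoid, and $\max a_i\log|z_i|^2+O(1)$ inside. By Stokes' theorem, the area of the curve in the ellipsoid is at least its Lelong number. Thus $d\mu\ge\min_im_ia_i$, which is the required bound. ∎

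### 4.2. Curves in surfaces

From now on $d\ge2$, $N=0$, and $m$ is as in (1.1). Put $\iota=k_1+k_2+1$, so that $m_1+m_2=\iota d$.

We use automatic transversality [HLS] in two settings. The first is a closed surface, with $J$ generic away from $p$; there $c$ denotes the Chern number of a sphere (compare [MS2]). The second is $(\mathbb C^*)^2$, with $J$ standard outside a compact shell around $p$ and generic in the shell. There we take punctured spheres with zeros and poles of prescribed orders, and $c$ denotes the number of punctures.

**Lemma 4.2.1.** *In either setting, a simple sphere with orders at least $(p_1,p_2)$ has $p_1+p_2\le c$. If equality holds, it is regular and counts positively.*

*Proof.* The index is $2(c-p_1-p_2)$. When it is zero, genericity implies that the orders are exact and that there are no other critical points.

Let $\mathcal T$ be the bundle of vector fields along the curve which are logarithmic at the punctures and whose components vanish to orders $p_1,p_2$ at the marked point. The vector fields on the domain vanishing at all special points form a line subbundle of $\mathcal T$. The quotient has degree $c-p_1-p_2-1=-1$. The linearized problem is a real Cauchy–Riemann operator on this quotient. All such operators are invertible, so the sign is that of a complex-linear one. ∎

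Suppose now that $k$ is $(2,0,1,\dots,1)$, $(1,0,2,1,\dots,1)$ or $(0,0,3,1,\dots,1)$. Let $W$ be a smooth complete intersection of degrees $k_3,\dots,k_n$. It is a plane, a quadric or a cubic surface, and a curve of degree $d'$ in $W$ has Chern number $\iota d'$.

**Lemma 4.2.2.** *If $W$ contains a simple rational algebraic curve of degree $d$ with orders $(m_1,m_2)$ in some chart, then $\mathcal N(d;m)>0$.*

*Proof.* The curve is isolated among such curves. Otherwise a variation $\xi$ would give a nonzero section $\xi\wedge du$ of a line bundle of degree $\iota d-2$, vanishing to order at least $m_1+m_2-1$. Being an isolated holomorphic zero, it persists under a small generic perturbation $J_W$.

Extend $J_W$ to $\mathbb{CP}^n$, preserving a flag of smooth hypersurface sections that cuts out $W$. Use their equations as $y_3,\dots,y_n$. A dominating sphere has $\operatorname{ord}y_i>k_id'$, so it lies in $W$ by positivity of intersections. The structure is then good by Lemma 4.2.1. Each normal direction contributes an operator on a line bundle of degree $k_id-m_i=-1$. Hence every curve counts positively. ∎

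For $q/d=f_j$, the required curves in the plane and quadric are the outer corner curves of [MS3, Theorem B]. For $q/d<f_\infty$ we follow the strategy of [MS4], allowing $\gcd(m_1,m_2)>1$.

**Lemma 4.2.3.** *Let $F_1,F_2$ be polynomials of degrees $\ell_1,\ell_2$ with simple nonzero roots. Let $e_1,e_2>0$ be coprime, with $e_1^2/\ell_1+e_2^2/\ell_2<e_1e_2$. Then there are polynomials $P,Q$ of degrees $e_1,e_2$ such that $P\mid F_1(Q)$ and $Q\mid F_2(P)$.*

*Proof.* By [GL, Theorem 1], the $(e_1,e_2)$ coefficient in the scattering diagram of $(1+tx)^{\ell_1}$ and $(1+ty)^{\ell_2}$ is nonzero.

By [GPS, Theorem 5.4], this coefficient is a sum of genus zero relative invariants. Their target is $\mathbb P(1,e_1,e_2)\supset\mathbb C^2$, with its toric fixed points removed and the points $(0,\text{root of }F_1)$ and $(\text{root of }F_2,0)$ blown up. The classes have intersection number one with the divisor at infinity, and zero with the proper transforms of the axes.

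So such a stable map exists. No component lies in a boundary divisor, since these are not compact. The component meeting infinity is therefore a curve $(P(t),Q(t))$ of the stated degrees which misses the transformed axes. This is the divisibility condition. ∎

*The plane.* Take $F_1=F_2=X^3-1$ and $(e_1,e_2)=(d-q,d-2q)$. The hypothesis of the lemma holds since $q/d<f_\infty$. We get $P^3+Q^3-1=PQR$ with $\deg R=d$. At $t=\infty$ the curve $[P:Q:R]$ passes through the node of $X^3+Y^3=XYZ$. There the equation of the cubic vanishes to order $3d$, while $P/R$ and $Q/R$ vanish to orders $q$ and $2q$. In a chart given by the two branches of the node, the orders are $(3d-q,q)$.

*The quadric.* Take $F_1=X^2-1$, $F_2=(X^2-1)(X^2-4)$ and $(e_1,e_2)=(d-3q,d-2q)$. Again the hypothesis holds. Put $P'=(Q^2-1)/P$. The plane curve $[P:P':Q]$ has degree $d-q$. Its multiplicities at $[1:-1:0]$ and $[4:-1:0]$ add up to $d-2q$.

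Blow up these two points and contract the line through them. We obtain a curve of degree $2(d-q)-(d-2q)=d$ on a smooth quadric. At $t=\infty$ the plane curve has contact $q$ with the line, and contact $2(d-q)$ with the transverse conic $Z^2=XY$. After the contraction its orders are $(2d-q,q)$.

*The cubic.* Define $C_j$ by $C_j(2\cos\vartheta)=2\cos j\vartheta$. The curve $(C_q,C_{d-q},C_d)$ lies on
$$X^2+Y^2+Z^2-XYZ=c$$
for $c=4$. At infinity, $X/Z$ and $Y/Z$ are local coordinates, and they vanish to orders $d-q$ and $q$. The curve is isolated up to affine reparametrization, by the argument of Lemma 4.2.2 on the crepant resolution. Polynomial solutions of these degrees are defined by $2d+1$ equations in $2d+3$ unknowns. So the curve persists for $c$ near $4$, where the surface is smooth.

In each case the degree of the map onto its image divides both $d$ and $q$, so the curve is simple. This proves Theorem 1.2.5 for these three values of $k$.

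### 4.3. Projection to a surface

Partition $\{1,\dots,n\}$ into sets $S_i$ of sizes $k_i$. On $\mathbb T=(\mathbb C^*)^n\subset\mathbb{CP}^n$ put $B_i=\prod_{j\in S_i}x_j$. Let $\mathbb T_0=\{B_i=1\text{ for }i\ge3\}$, with cocharacter lattice $\Lambda\subset\mathbb Z^n$.

Let $y_1,y_2$ be complex linear combinations of the $\log x_j$. Put $x_j=P_j/P_0$, for polynomials of degree at most $d$ with $P_j(0)=1$. Consider the system
$$\prod_{j\in S_i}P_j=P_0^{k_i}\quad(i\ge3),\qquad y_1=O(t^{m_1}),\qquad y_2=O(t^{m_2}).\tag{4.2}$$
It has $(n+1)d-2$ equations in $(n+1)d$ unknowns. Call a nonconstant solution *isolated* if all nearby solutions are its reparametrizations. An isolated solution persists under small holomorphic deformations of the system. Its polynomials have no common zero on $\mathbb{CP}^1$, since such a zero could be moved.

**Proposition 4.3.1.** *If (4.2) has an isolated solution for some $y_1,y_2$, then $\mathcal N(d;m)>0$.*

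*Proof.* The pairs $(y_1,y_2)$ admitting an isolated solution form a constructible open set, which therefore contains a dense Zariski open set. We may thus assume that $(y_1,y_2)$ factors through a lattice surjection $\pi:\Lambda\to\mathbb Z^2$. We may also assume that

$(*)$ $\pi$ is injective on the span of any two vectors of $\Lambda$ with entries bounded by $d$.

Extend $\pi$ to the projection for a splitting $\mathbb T=\mathbb S\times\mathbb T'$, with $\mathbb S\cong(\mathbb C^*)^2$ contained in $\mathbb T_0$. Complete $y_1,y_2$ to a chart at $p=1$, with $y_i=B_i-1$ whenever $i\ge3$ and $k_i>0$.

Choose a generic $J_{\mathbb S}$ which is $\varepsilon$-close to the standard structure and differs from it only on a compact shell $K$ around $1$. Put $J_\infty=J_{\mathbb S}\oplus i$. Define $J_R$ by turning off the perturbation on $\mathbb S\times\{x'\}$ as the norm of $\log|x'|$ goes from $R$ to $2R$. Then $J_R$ extends to $\mathbb{CP}^n$. It is tamed by any Kähler form that is a multiple of the flat product form on a large compact subset of $\mathbb T$.

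The functions $B_i$ with $i\ge3$ remain holomorphic, so dominating spheres lie in $\overline{\mathbb T_0}$. Every $J_R$-sphere of degree at most $d$ with $u(0)=1$ can be written $u=u_Pe^\xi$. Here $u_P$ is the algebraic curve with the same zeros and poles, and $\xi$ is smooth with values in $\operatorname{Lie}\mathbb S$. The area of $\pi u$ over $K$ is bounded in terms of $d$. Hence, uniformly in $R$,
$$\|d\xi\|_{L^2}=\sqrt2\,\|\bar\partial\xi\|_{L^2}\le C\varepsilon.\tag{4.3}$$

**Step 1:** *Curves for $J_\infty$.* Let $v$ be a simple punctured $J_\infty$-sphere in $\mathbb T_0$ of degree $d'\le d$. Each puncture has a *charge* $e=(\operatorname{ord}x_j)\in\Lambda\setminus0$, and
$$d'=\sum_{\text{punctures}}\max(0,-e_1,\dots,-e_n).\tag{4.4}$$
At each puncture, one of the $\iota$ homogeneous coordinates indexed by $\{0\}\cup S_1\cup S_2$ vanishes. So there are at most $\iota d'$ punctures.

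Write $\pi v=\bar v\circ\phi$ with $\bar v$ simple. By $(*)$, punctures over the same puncture of $\bar v$ have charges proportional to their ramification indices. Thus $d\log x'$ is pulled back by $\phi$, and $v$ factors locally through $\phi$. Since $v$ is simple, $\phi$ is unbranched away from the punctures. In particular $\bar v$ and $v$ have the same orders in $y_1,y_2$.

By Lemma 4.2.1 these orders have sum at most $\iota d'$. If $v$ is dominating, it follows that $m_1d'/d$ is an integer. So $d'=d$, and both $v$ and $\bar v$ have $\iota d$ punctures. The sign argument of Lemma 4.2.1 then applies to $\pi v$.

**Step 2:** *For large $R$, the structure $J_R$ is good and agrees with $J_\infty$ near every curve in $\mathcal M$.* Take dominating spheres $u_R$ of degree $d'$, with $R\to\infty$. Pass to a subsequence whose punctured, marked domains converge to a stable curve. Give each node the total charge of the punctures beyond it.

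Keep the components joined to the marked point through nodes of charge zero. On the corresponding parts of the domains, away from the punctures and the other nodes, $d\log u_P$ is bounded in $L^2$. By (4.3), so is $d\log u_R$. Since $\mathbb T$ is flat and aspherical, Gromov compactness gives convergence there to a $J_\infty$-curve. Its components have finite area in a product compactification of $\mathbb S\times\mathbb T'$, so they extend over their punctures with the indicated charges.

By subadditivity of (4.4), the components appearing in (4.1) have total degree at most $d'$. So one of them covers a dominating curve. By Step 1, $d'=d$ and this component has $\iota d$ punctures. Thus the domains do not degenerate, and $\pi u_R$ loses no area in $\mathbb{CP}^1\times\mathbb{CP}^1$. By monotonicity, $\pi u_R$ avoids $K$ on fixed small disks about the punctures. This proves the claim.

**Step 3:** *All local degrees are positive.* Use $(P,\xi)$ as unknowns near a curve in $\mathcal M$. The constraints with $i\ge3$ are the binomial equations in (4.2), which are holomorphic in $P$. The curve has $\iota d$ distinct punctures. So near $P$, the zero set of these equations is the manifold obtained by moving the punctures.

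This manifold has codimension $\sum_{i\ge3}k_id$, which is the number of equations. The equations therefore cut it out with positive multiplicity. On it, the remaining equations are those for $\pi u$, and they have a positive regular zero by Step 1. The local degree is the product of the two, and is positive.

**Step 4:** *$\mathcal M$ is nonempty.* Choose a small isolating neighborhood $U$ of the algebraic solution, in a slice for reparametrization. Deform the standard structure to $J_R$ by turning on the perturbation.

Spheres with $P\in\overline U$ do not bubble, since the $P_j$ have no common zero. By (4.3) and elliptic regularity, their jets at $0$ are close to those of $u_P$, uniformly in $R$ as $\varepsilon\to0$. So for small $\varepsilon$ no solution has $P\in\partial U$. The degree over $U$ thus remains equal to the positive multiplicity of the algebraic solution. ∎

### 4.4. Hermite–Padé solutions

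It remains to solve (4.2) when $k$ is not one of the three vectors of §4.2.

Suppose that $P_0$ has $d$ simple zeros on $\mathbb{CP}^1$. Solving the binomial equation for $S_i$ then amounts to assigning a charge in $\mathbb Z^{S_i}$ to each zero. Each charge must have entries at least $-1$ with sum zero, and the charges must add up to zero. By a *root* we mean a difference of two distinct basis vectors indexed by the same $S_i$.

**The case $k_1=k_2=0$.** Since the cubic surface is excluded, there are roots $\alpha,\alpha'$ with disjoint supports. Choose $(y_1,y_2)$ sending them to $(1,1)$ and $(1,-1)$. Put the marked point at infinity, and set
$$y_i=\log\frac{C_{m_i}(t)+2}{C_{m_i}(t)-2}=O(t^{-m_i}).$$
The form $(dy_1,dy_2)$ has residue $(\pm2,0)$ at $m_1-1$ points, residue $(0,\pm2)$ at $m_2-1$ points, and residue $(\pm1,\pm1)$ at $t=\pm2$. These $d$ points are distinct because $\gcd(m_1,m_2)=1$.

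The residues come from the allowed charges $\pm\alpha\pm\alpha'$, $\pm\alpha$ and $\pm\alpha'$, so we have a solution. Fix the points $\pm2$. The equations for each $y_i$ are then weighted power sums in its other $m_i-1$ poles, with a nonzero Vandermonde Jacobian. So the solution is isolated.

**The case $k_1>0$.** Put $r_i=m_i-k_id$, so that $r_1+r_2=d$. We first solve the two constraints separately.

**Lemma 4.4.1.** *Let $k,r\ge1$ and $d\ge r$. Each of the following systems, in a polynomial $V$ of degree at most $r-1$, has a finite nonempty solution set in $\mathbb{CP}^{r-1}$. Every solution has $r-1$ distinct nonzero roots, and in (i) these differ from $-1$.*

(i) *The coefficients of $((1+t)V)^k\log(1+t)$ in degrees $k(r+1)+j$, $0<j<r$, vanish.*

(ii) *The coefficients of $V^ke^t$ in degrees $kd+j$, $0<j<r$, vanish.*

*Proof.* There are $r-1$ homogeneous equations, so solutions exist. Let $e=\operatorname{ord}_0V$, and let $Q$ be the part of the series below the vanishing range.

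In (i), regard $P=(1+t)V$ as a section of $\mathcal O(r+1)$, with $D$ distinct zeros other than $0$. The nonzero form $d(\log(1+t)-Q/P^k)$ has at most $k(r+1-e)+D$ poles, counted with order. It vanishes at $0$ to order at least $k(r+1-e)+r-1$. Hence $D\ge r+1$.

In (ii), let $V$ have $D$ distinct nonzero roots. The form $dt-d\log(Q/V^k)$ has at most $2+k(d-e)+D$ poles. It vanishes at $0$ to order at least $k(d-e)+r-1$. Hence $D\ge r-1$.

This proves the claims about roots. The solution sets miss the hyperplane $V(0)=0$, so they are finite. ∎

When $k_2=0$ we replace (ii) by the classical Padé approximant $V_+/V_-=e^t+O(t^{r_2})$. We take $\deg V_++\deg V_-=r_2-1$ and $\epsilon:=\deg V_+-\deg V_-\in\{0,1\}$. This approximant is unique. The same count of poles shows that $V=V_+V_-$ has distinct nonzero roots.

Now choose linear combinations $\ell,\ell'$ of the $\log x_j$ as follows.

- Suppose $k_2>0$. After possibly exchanging the indices $1$ and $2$, there is a root $\alpha$ supported outside $S_2$. Put $\ell=\log x_j$, where $\alpha_j=1$, and put $\ell'=\log B_2$.
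- Suppose $k_2=0$. Since the plane and quadric are excluded, there are independent roots $\alpha,\alpha'$ such that $\alpha+\alpha'$ has entries in $\{0,\pm1\}$. Let $\ell,\ell'$ be dual to them.

For parameters $\tau,\lambda$ put
$$y_1=\tau^{-1}\log B_1-\ell,\qquad y_2=\ell'-\lambda\ell.$$
Introduce a new unknown $Q$ by $\prod_{j\in S_1}P_j=P_0^{k_1}+\tau Q$. The system then extends holomorphically to $\tau=0$, with the same difference between the numbers of unknowns and equations. At $\tau=0$ the binomial equation also holds for $S_1$, and $y_1=Q/P_0^{k_1}-\ell$. It suffices to find an isolated solution there.

We seek one with
$$P_0=(1+t)\,V_1(t)\,V_2(\lambda t),\qquad\deg V_i=r_i-1,$$
so that $P_0$ also vanishes at $\infty$. Give $-1$ the charge $\alpha$ and $\infty$ the charge $-\alpha$. Give the other zeros charge zero. If $k_2=0$, modify this by writing $V_2=V_+V_-$, giving the zeros of $V_\pm$ the charges $\pm\alpha'$, and subtracting $\epsilon\alpha'$ at infinity. In both cases $\ell=\log(1+t)$.

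The first constraint determines $Q$. It also requires the coefficients of $P_0^{k_1}\log(1+t)$ in degrees $k_1d+j$, $0<j<r_1$, to vanish.

If $k_2>0$, the second constraint determines $\prod_{j\in S_2}P_j$, and hence its factors up to finitely many choices. It also requires the coefficients of $P_0^{k_2}(1+t)^\lambda$ in degrees $k_2d+j$, $0<j<r_2$, to vanish. If $k_2=0$, it says that $(V_+/V_-)(\lambda t)=(1+t)^\lambda+O(t^{r_2})$.

Divide the first set of equations by $\lambda^{k_1(r_2-1)}$, and write the second set in the variable $\lambda t$. Both become holomorphic in $1/\lambda$. At $1/\lambda=0$ they decouple into system (i) for $V_1$ and system (ii), or the Padé problem, for $V_2$.

By Lemma 4.4.1 there is an isolated solution at $1/\lambda=0$. So there is one for large $\lambda$, and its polynomial $P_0$ has $d$ simple zeros. Every nearby solution at $\tau=0$ has the same charges, and a reparametrization moves its two distinguished zeros to $-1$ and $\infty$. The solution is therefore isolated in the full system, and it persists for small $\tau\ne0$.

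By Proposition 4.3.1, this completes the proof of Theorem 1.2.5, and hence of Theorem 1.2.2. ∎
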